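\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wr}{Wr}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fv}{\mathfrak v}
\newcommand{\hS}{\widehat S}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Curves of infinite Ueda type on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth curves of infinite Ueda type on complex projective surfaces. Such a curve is a fiber, a pole of a logarithmic $1$-form (up to a double cover), or a pull-back of the cubic on a nine-point blow-up of the plane. We deduce which smooth curves of self-intersection zero have Stein complement.
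\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected curve of genus $g$ with $C^2=0$ on a smooth complex projective surface $S$. Its normal bundle $N$ is unitary flat.

\begin{dfn}
The curve $C$ has {\bf infinite Ueda type} if $\cO_S(C)$ is unitary flat on the formal completion $\hS$ of $S$ along $C$.
\end{dfn}

Curves of finite type resemble ample curves: they have pseudoconcave neighborhoods \cite{Ueda}. Pereira and Thom \cite{PT} use this, when $N$ is trivial, to recover $S$ birationally from $\hS$. Curves of infinite type behave differently, and they include the counterexamples to the projective formal principle found by Filip and Tosatti \cite{FT}. For $g\ge2$, infinite type imposes conditions at every order, so one expects it to occur only for a global reason.

\subsection{The classification}
We prove that there are exactly three such reasons.

\begin{THM}\label{A}
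The curve $C$ has infinite Ueda type if and only if one of the following holds.
\begin{enumerate}
\item $C$ is the support of a fiber of a fibration of $S$.
\item A positive multiple of $C$ is numerically equivalent to a divisor disjoint from $C$, or $C$ splits into two disjoint copies in a connected normal double cover of $S$ unramified along $C$.
\item There is a dominant rational map $\pi:S\dashrightarrow X$, where $X$ is the blow-up of $\PP^2$ at nine, possibly infinitely near, points of a smooth cubic. Near $C$ the map $\pi$ is regular, and the strict transform $Z$ of the cubic pulls back to a positive multiple of $C$.
\end{enumerate}
\end{THM}

Ueda \cite{Ueda} treated torsion normal bundles. Claudon, Loray, Pereira and Touzet \cite{CLPT}, and Pereira and Thom \cite[Theorem B]{PT}, treated the case where a power of $N$ extends to a flat bundle on $S$. For elliptic curves one can use the classification of surfaces, see \cite{Neeman,CFSTZ}. We know of no earlier classification in genus $g\ge2$ when no power of $N$ extends.

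Recent work has settled the separate question of convergence. Infinite type implies that $\cO_S(C)$ is unitary flat on an actual neighborhood of $C$. This is due to Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} in genus one and to Koike and Takakura \cite{KT} in general. Theorem~\ref{A} says which pairs have such neighborhoods.

\subsection{Stein complements and semipositivity}
Hartshorne \cite[Problem VI.3.4]{Hartshorne} asked whether $S\setminus C$ is Stein when it contains no complete curve. We find all the exceptions with $C$ smooth.

\begin{THM}\label{B}
The surface $S\setminus C$ is Stein if and only if $C$ meets every other curve of $S$ and neither (2) nor (3) holds. The bundle $\cO_S(C)$ has a smooth metric of semipositive curvature if and only if (1), (2) or (3) holds.
\end{THM}

In particular, infinite type, Steinness and semipositivity are preserved when $(S,C)$ is conjugated by an automorphism of the field $\mathbb C$.

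\subsection{Method}
The proof is arithmetic. Over a number field, a non-torsion $N$ has positive N\'eron--Tate height. Section~\ref{S:alg} uses this in place of positive degree to show that formal functions with small denominators are algebraic, in the tradition of \cite{Bost}.

Section~\ref{S:primes} shows that closed formal $1$-forms have large denominators only at primes where a multiple of $C$ moves in a pencil. Compare the pencils in \cite{TotaroFq}, the poles at torsion parameters in \cite{FT}, and the estimate for principal parts in \cite{KT}. At those primes, Section~\ref{S:tubes} constructs a $p$-adic analogue of Fujita's flat summand. It gives a factor of the Jacobian of the pencil, and then global $2$-forms. Section~\ref{S:proof} concludes.

\section{Ueda theory}\label{S:ueda}

We work in characteristic zero and replace the ground field $K$ by finite extensions when needed. From now on $N$ is not torsion. Let $I$ be the ideal of $C$, let $C_k=\Spec\cO_S/I^k$, and let $q=h^1(S,\cO_S)$.

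\subsection{Closed formal forms}
Let $E$ be the space of closed sections of $\Omega^1_{\hS}(\log C)$, and $E_0$ the subspace of those with residue zero. An element of $E$ is determined by its restriction to $C$. Indeed, if the restriction vanishes then the form has a primitive in $I$, whose leading term would be a section of some $N^{-k}$.

Put $H^1=H^1_{dR}(C)=H^1_{dR}(\hS)$. The natural map $\tau:H^1\to H^1(\hS,\cO)$ has kernel $E_0$. The space $H^1$ is the Lie algebra of the group of line bundles with connection on $C$, and these extend uniquely to flat bundles on $\hS$.

Let $A\subset\Pic^0(C)$ be the smallest abelian subvariety containing a positive power of $N$. The bundles with connection pulled back by $C\to A^\vee$ form a subgroup $A^\natural$, with Lie algebra $H_A\subset H^1$. An element of $E$ with residue $n\in\mathbb Z$ defines a flat connection on $\cO_{\hS}(nC)$. The unitary connection on a point of $A$ lies in $A^\natural$. So infinite type implies the algebraic condition
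\begin{equation}\tag{$*$}\label{star}
\text{there is $\omega\in E$ with residue $1$ such that a power of $(N,\omega)$ lies in $A^\natural$.}
\end{equation}
We put $E_A=K\omega\oplus(E_0\cap H_A)$.

\subsection{Pairs which are not logarithmic}
Call $(S,C)$ \emph{logarithmic} if it satisfies (2) of Theorem~\ref{A}.

\begin{lemma}\label{L:basic}
Assume \eqref{star}, and that $(S,C)$ is not logarithmic.
\begin{enumerate}
\item $H^1_{dR}(S)$ injects into $H^1$, and $A$ is not contained in the image of $\Pic^0(S)$.
\item A meromorphic function on $\hS$ which is algebraic over $K(S)$ is rational.
\item A rational element of $E$ is a global holomorphic form.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If injectivity fails, a non-constant map to an abelian variety contracts $C$. By the Hodge index theorem $C$ supports a fiber, so $N$ is torsion. If $A$ comes from $\Pic^0(S)$, then by \eqref{star} some $\cO_S(nC)$ is isomorphic on $\hS$ to a numerically trivial bundle of $S$. By \cite[Theorem B(1)]{PT} there is a closed logarithmic form with residue $C$ near $C$, on $S$ or on an \'etale double cover. Its residue divisor is numerically trivial, so the pair is logarithmic.

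(2) The function defines a finite normal cover $S'\to S$ with a section over $\hS$. On a resolution of the Galois closure, the connected components of the pull-back of $C$ are numerically proportional. Three of them would be fibers of a fibration \cite[Theorem 2.1]{Totaro}, so there are at most two. The stabilizer of one of them fixes $K(S')$. Hence $S'\to S$ has degree at most two, and degree two is excluded.

(3) By the Hodge index theorem and our assumption, the curves disjoint from $C$ have negative definite intersection matrix. Together with $C$ they are therefore numerically independent, so the form has no residues. Its class in $H^1_{dR}(S)$ is holomorphic on $C$, hence holomorphic by (1). The corresponding global form has the same restriction to $C$, so the two forms agree.
\end{proof}

\section{An algebraicity criterion}\label{S:alg}

Let $K$ be a number field. We allow parameters, although they are needed only in Section~\ref{S:proof}. Thus $(S,C)$ is a family over a smooth $K$-variety $T$ with normal projective compactification $\overline T$. Fix $o\in T(K)$ with $N_o$ not torsion, and local parameters $x_1,\dots,x_d$ at $o$. Fix a section $P$ of $C$ and rational functions $z,w$ which are relative coordinates along $P$, with $C=\{w=0\}$.

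\subsection{Moderate functions}
Consider a quotient $h$ of two sections of a line bundle on $\hS$, whose denominator does not vanish at $P$. Write $h=\sum h_{ij}z^iw^j$ and $h_{ij}=\sum h_{ij\alpha}x^\alpha$. We call $h$ \emph{moderate} if the following hold.
\begin{itemize}
\item[(M1)] For each $k$ and each place $\fv$ there is $\rho_\fv(k)\in(0,1]$, equal to $1$ for almost all $\fv$, such that
\[
|h_{ij\alpha}|_\fv\le\rho_\fv(k)^{-(1+i+j+|\alpha|)}\ \text{ for }j\le k,\qquad \sum_\fv\log\frac1{\rho_\fv(k)}\le k^{o(1)}.
\]
\item[(M2)] There is a divisor $D$ on $\overline T$ with $h_{ij}\in H^0(\overline T,(1+i+j)D)$.
\end{itemize}

\begin{thm}\label{T:alg}
A moderate function is algebraic over the function field of $S$.
\end{thm}

\begin{proof}
Suppose not. Choose a line bundle $\mathcal L$ on $\hS$ of which $1,z,w,h$ are sections. Let $n$ be large and $k_0=\lfloor c_0n^2\rfloor$, with $c_0>0$ small. We seek a polynomial $Q$, of degree $\le k_0$ in $x$ and $\le n$ in the other variables, such that $Q(x,z,w,h)$ is divisible by $w^{k_0}$.

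A leading coefficient in $w$ of order $j$ is a section of $\mathcal L^n\otimes N^{-j}$, which has degree $O(n)$. It vanishes if its first $O(n)$ coefficients in $z$ do. By (M2), each of these vanishes if it does so to order $O(k_0)$ at $o$. This gives $O(nk_0^{d+1})$ linear equations in at least $cn^3k_0^d$ unknowns. By (M1) and Siegel's lemma there is a solution $Q\ne0$ of logarithmic height at most $k_0^{1+o(1)}$.

Let $k\ge k_0$ be the order of $Q(x,z,w,h)$ in $w$. Let $\varphi(z)$ be a non-zero coefficient of $w^kx^\alpha$ with $|\alpha|$ minimal. Then $|\alpha|=O(k)$, and $\varphi$ is the expansion of a section of $\mathcal L^n\otimes N^{-k}$ on $C_o$. Let $P_1,\dots,P_r$ be its zeros, so that $r=O(n)$.

For each $\fv$, the coordinate $z$ identifies a neighborhood of $P$ with a disc $|z|<r_\fv$ on which our trivializations are valid, with $r_\fv=1$ for almost all $\fv$. The functions $\log(r_\fv/|z|_\fv)$, extended by zero, sum to a Weil height $\mathrm{ht}$ for the divisor $P$. Apply Jensen's formula to $\varphi$ on the discs of radius $r_\fv\rho_\fv(k)$, halved at infinite places. Summing over $\fv$ and applying the product formula to the leading coefficient of $\varphi$, we get
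\[
\sum_i\mathrm{ht}(P_i)\le k^{1+o(1)}.
\]
On the other hand, $\sum(P_i-P)$ is the sum of $-kN_o$ and $n$ times a fixed class. Its N\'eron--Tate height is therefore at least $ck^2$. By Cauchy--Schwarz, $k^2\le n\,k^{1+o(1)}$. This contradicts $n=O(\sqrt k)$.
\end{proof}

\subsection{Estimates at a fixed place}
Cover $\hS$ by two affine sets $U_0,U_1$ with \'etale coordinates $(z_i,w_i)$. These give retractions onto $C$. Any $e\in E$ can be written
\begin{equation}\label{E:local}
e=\lambda_i+da_i,\qquad a_i\in I,
\end{equation}
where $\lambda_i-\Res(e)\,dw_i/w_i$ is pulled back from $C$. The coboundary $\delta a=a_1-a_0$ is the primitive of $\lambda_0-\lambda_1$ vanishing on $C$. It converges at every place. Where the data are integral, so is $j$ times its coefficient of $w^j$.

\begin{lemma}\label{L:fixed}
At a fixed place $\fv$, the $a_i$ satisfy the bound in (M1) with $\log(1/\rho_\fv(k))=O((\log k)^c)$. Along a fixed prime divisor of $\overline T$, the pole orders of their coefficients grow at most linearly.
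\end{lemma}

\begin{proof}
We first bound a $0$-cochain $a$ of $N^{-j}$ by its coboundary. At an infinite place, \cite[Lemma 4]{Ueda} gives $\|\delta a\|\ge c\,\mathrm{dist}(N^j,0)\|a\|$. The lower bound for linear forms in abelian logarithms \cite{PW} gives $\mathrm{dist}(N^j,0)\ge\exp(-c(\log 2j)^c)$.

At a non-archimedean place, take a semistable model on which a power $N^n$ extends with degree zero on every component, and use the induced metric. Suppose $\|a\|=1$ and $\|\delta a\|<1$. Then $a^{\otimes n}$ is a section modulo an element of size $\|\delta a\|$. It is non-zero on the reduced special fiber, so it vanishes nowhere. Hence $\|\delta a\|\ge\mathrm{dist}(N^{nj},0)\ge c|j|_\fv$. This also applies to the generic fiber and a divisorial valuation of $K(T)$, where $|j|=1$.

Now expand $\delta a$ in $x$ and $w$. The coboundary of the coefficient of $x^\alpha w^j$, for $1\le j\le k$, is a given term plus a linear expression in coefficients of lower total degree and of $w$-order at most $j$. The gluing maps converge. Cauchy's estimates, on nested covers at infinite places as in \cite[\S4]{Ueda}, bound that coefficient inductively by $M^{j+|\alpha|}$. Here $M$ is a constant times the largest loss found above for $j\le k$.
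\end{proof}

\section{Reduction modulo primes}\label{S:primes}

In this section and the next, $(S,C)$ is defined over a number field $K$, satisfies \eqref{star}, and is not logarithmic.

\subsection{Resonant primes}
By noetherianity we can fix $\ell$ with the following properties.
\begin{itemize}
\item[(a)] $E$ is the space of closed logarithmic $1$-forms modulo $I^\ell$.
\item[(b)] A linear relation between elements of $E\wedge E$ and of $H^0(S,K_S+C)$ holds as soon as it holds modulo $I^\ell$.
\item[(c)] A non-zero $e\in E_0$ vanishes along a formal curve as soon as its zero scheme in $C_j$ has length at least $j$ for every $j\le\ell$.
\end{itemize}
Let $\fp\mid p$ be a prime of $K$, with completed local ring $R$ and residue field $\kappa$. We discard finitely many primes. So $p$ is large and unramified, and $(S,C)$ has good reduction. The finitely many linear maps used below between cohomology groups of $S$, $C$ and $C_\ell$ have free cokernels and commute with base change. The letter $c$ denotes constants independent of $\fp$.

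Let $m$ be the order of $N$ modulo $\fp$. Since $N^j$ has height $O(j^2)$, only $O(k^3)$ primes have $m\le k$. We may therefore assume that $m$ is large, in particular $m>\ell$.

Let $\nu\ge0$ be maximal such that $\cO(mC)|_{C_\ell}$ is trivial modulo $p^\nu$. Taking logarithms of transition functions shows that the corresponding exponent for $\cO(nmC)$ is $\nu+v_p(n)$. Put $b=\lfloor\log_p2m\rfloor$, so that $b\le2m/p$. We call $\fp$ \emph{resonant} if $\nu>1000\,gb$. On a first reading one may take $b=0$.

A form $e\in E$ is \emph{controlled} at $\fp$ if its coefficient of $w^j$ has norm at most $p^{cj/p}$ for every $j$.

\begin{lemma}\label{L:control}
Every $e\in E$ is controlled at the non-resonant primes. If $e$ is controlled at almost all primes, then it is a global holomorphic form.
\end{lemma}

\begin{proof}
We use \eqref{E:local}. Suppose that, after scaling, $\delta a$ is integral modulo $I^{n+\ell}$ and $a$ is integral modulo $I^n$. If $m\nmid n$, then $N^{-n}$ has no section modulo $p$, so $a$ is integral modulo $I^{n+1}$. This step only uses $\delta a$ modulo $I^{n+1}$. In particular, at every prime,
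\begin{equation}\label{E:low}
\text{for $j<m$ the coefficient of $w^j$ has norm at most $p^{\lfloor\log_pj\rfloor}$.}
\end{equation}
If $m\mid n$, write the non-integral part of $a$ modulo $I^{n+\ell}$ as $p^{-u}h$ with $u$ minimal. If $u>0$, then $h$ is a section of $\cO(-nC)|_{C_\ell}$ modulo $p^u$. It is non-zero on $C$ modulo $p$ because $m>\ell$. So it is a trivialization, and $u\le\nu+v_p(n/m)$.

By induction, the coefficient of $w^j$ has a denominator of exponent at most
\[
\lfloor\log_p(j+\ell)\rfloor+j\nu/m+j/(p-1).
\]
At a non-resonant prime this is at most $cj/p$.

For the second assertion, \eqref{E:low} shows that $e$ is integral to order $k$ unless $p\le k$ or $m\le k$. Over these $O(k^3)$ primes, $\sum\log p/p=O(\log k)$. With Lemma~\ref{L:fixed} at the remaining places, the coefficients of $e$ are moderate. Apply Theorem~\ref{T:alg} and Lemma~\ref{L:basic}.
\end{proof}

\subsection{The pencil}
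From now on $\fp$ is resonant, and $\eps=p^{\nu-2b}$.

\begin{prop}\label{P:pencil}
There is an integral $e_0\in E_A\otimes K_\fp$ with residue $m$ such that $(N^m,e_0)=\exp(v)$ with $v\in p^\nu H_A$. Modulo $\eps$, the bundle $\cO_S(mC)$ has a section $f$ without zeros on $C$. The resulting map $f:S_{R/\eps}\to\PP^1$ has fiber $mC$ over $\infty$, $f_*\cO=\cO$, and $R^1f_*\cO$ is locally free.
\end{prop}

Here ``integral'' refers to the restriction of $e_0$ to $C$.

\begin{proof}
A trivialization of $\cO(mC)|_{C_\ell}$ modulo $p^\nu$ gives a closed logarithmic form there. By (a) it lifts to $e_0=m\omega+\beta$ with $\beta\in E_0$. Then $(N^m,e_0)=\exp(v)$ with $v\in p^\nu H^1$, and $v\equiv\beta$ modulo $H_A$. Changing $\beta$ by an element of $p^\nu E_0$, we get $e_0\in E_A$ and $v\in H_A$.

The image of $v$ in $H^1(C,\cO)$ is $m\log N$. By Lemma~\ref{L:basic}(1), $v$ has a finite valuation $\nu_1\ge\nu$ modulo $E_0+H^1_{dR}(S)$. Write $v=v_0+v_1+v_2$ with $v_0\in p^\nu E_0$, $v_1\in p^{\nu_1}H^1$ and $v_2\in p^\nu H^1_{dR}(S)$. Let $\mathcal P=\exp(v_2)$, a line bundle on $S_R$ which is trivial modulo $p^\nu$.

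Represent $\tau(v_1)$ by a cocycle $\xi$ divisible by $p^{\nu_1}$ on $C_\ell$ and by $p^{\nu_1-b}$ on $C_{2m}$. Then $p^{-\nu_1}\xi$ is non-zero modulo $p$ in $H^1(C_\ell,\cO)/H^1(S,\cO)$. Over $K_\fp$, the bundle $\cO_{\hS}(mC)\otimes\mathcal P^{-1}$ has local generators $y_i$, which are integral generators on $C$, with $y_1=\exp(\xi)y_0$.

As in Lemma~\ref{L:control}, the $y_i$ are integral modulo $I^m$. Modulo $I^{2m}$ write $y_i=y_i'+p^{-u}h_i$, with $y_i'$ integral, $h_i$ an integral local section of $\mathcal P^{-1}|_{C_m}$, and $u$ minimal. If $u>0$, then $h$ is a section modulo $p$, hence a non-zero constant.

We claim that $u\le b$. By Serre duality, some section of $K_S+\ell C$ modulo $p$ has non-zero residue pairing with $p^{-\nu_1}\xi$. It lifts to a section $\vartheta$ of $(K_S+\ell C)\otimes\mathcal P$ over $R$, because $H^1(S_\kappa,\cO(-\ell C))=0$. The residue of a coboundary vanishes, so
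\[
0=\Res\big(\vartheta\,(\exp\xi-1)\,y_0'\big)+p^{-u}\Res\big(\vartheta\,(\exp\xi-1)\,h_0\big).
\]
The first residue is divisible by $p^{\nu_1-b}$. If $u>0$, the second has valuation exactly $\nu_1$. The claim follows.

Modulo $p^u$ the cochain $h$ is now a section of $\mathcal P^{-1}|_{C_m}$. We may thus take it to be a constant multiple of the trivialization of $\mathcal P^{-1}$ modulo $p^\nu$. Then $y'$ trivializes $\cO(mC)|_{C_{2m}}$ modulo $\eps$. The obstruction to extending $y'|_{C_m}$ to $S$ lies in $H^1(S,\cO/\eps)$ and vanishes on $C$, so it is zero. This gives $f$.

Finally, $H^0(C_m,\cO)=\kappa$ modulo $p$. So $f_*\cO=\cO$, and $R^1f_*\cO$ is free at $\infty$. Torsion elsewhere would give a non-zero class of $H^1(S_\kappa,\cO)$ vanishing on $C$.
\end{proof}

Choose local lifts $f_i$ of $f$ to $R$. Let $t$ be the coordinate of $\PP^1$, and put $s=1/t$, $s_i=1/f_i$ and $\theta=ds_i/s_i$. Modulo $\eps$ the form $\theta$ is independent of $i$, and it equals $e_0$ on $C_\ell$. The cocycle $(f_1-f_0)/\eps$ defines, modulo $\eps$, a section $\sigma$ of $R^1f_*\cO\otimes\cO(1)$. The maximality of $\nu$ gives
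\begin{equation}\label{E:sigma}
|\sigma(\infty)|\ge p^{-2b}.
\end{equation}

\begin{lemma}\label{L:theta}
On $\{|s_i|<1\}$ the logarithmic form $\theta$ has norm at least $|m|^{2g}\ge p^{-2gb}$, except over finitely many discs $|s-s_*|<|s_*|$.
\end{lemma}

\begin{proof}
If $p\nmid m$, the norm is $1$. Otherwise $\theta|_C$ reduces to the non-zero holomorphic form attached to the $p$-torsion bundle $N^{m/p}$. At a zero of order $\mu\le2g$, write $\theta=\alpha\,dz+\alpha'dw/w$, where $\alpha'(z,0)=m$. The resultant $\Delta(w)$ with respect to $z$ lies in $(\alpha,\alpha')$, and $|\Delta(0)|=|m|^\mu$. If $|\theta|<|m|^\mu$, then $|w-w_*|<|w_*|$ for one of the finitely many zeros $w_*$ of $\Delta$. It remains to note that $s_i/w^m$ is a unit.
\end{proof}

\subsection{The shape of the denominators}
The \v Cech modules $\check C^0,\check C^1$ of $\cO_{\hS}$ over $R$ are topologically free over $R[[s]]$, where $s$ acts as $s_i$ on $U_i$ and as $s_0$ on the overlap. We use the norms $\|\sum c_js^j\|=\sup|c_j|\eta^j$, with $\eta=p^{-6m/p}\le p^{-3b}$.

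\begin{prop}\label{P:poles}
Every integral $e\in E\otimes K_\fp$ can be written on $U_i$ as
\[
e=\psi_e(s_i)\,\theta+e',\qquad\psi_e\in sK_\fp[[s]],\qquad\|e'\|,\ \|\eps\psi_e\|\le p^{cb}.
\]
Moreover $\|\psi_{e_0}\|\le p^{cb}$. Any bound $\|\psi_e\|\le p^{cb}$ implies that $e$ is controlled.
\end{prop}

\begin{proof}
The map $\delta$ respects the $s$-adic filtration and is $R[[s]]$-linear modulo $\eps$. By Proposition~\ref{P:pencil} we can write $\check C^0=R[[s]]\oplus\check C'$, where $\delta$ maps $\check C'$ isomorphically onto a filtered direct summand of $\check C^1$. The quotient is a finite sum of copies of $R[[s]]$ lifting $R^1f_*\cO$. Define
\[
\delta'(\psi)=\eps^{-1}\int_{s_0}^{s_1}\psi(s)\,\frac{ds}s .
\]
This operator is integral, respects the filtration, and modulo $\eps$ is multiplication by $-\sigma$. By \eqref{E:sigma}, some coordinate of $\sigma$ has an inverse of norm at most $p^{2b}$. A Neumann series then gives a filtered left inverse of $\delta'\oplus\delta|_{\check C'}$ of norm at most $p^{2b}$.

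In \eqref{E:local} write $a=\Phi(s)+a'$ along this decomposition, and put $\psi_e=s\Phi'$. Then $\delta a=\delta'(\eps\psi_e)+\delta a'$, and $\|\delta a\|\le p^b$. This gives the bounds.

For $e_0$ we may instead take each $\lambda_i$ to be $\theta$ plus $\eps$ times an integral form pulled back from $C$. Then $\|\delta a\|\le|\eps|p^b$. The last assertion follows from \eqref{E:low} and $b\le2m/p$.
\end{proof}

\begin{lemma}\label{L:criteria}
A non-zero $e\in E$ is a global holomorphic form in each of these cases:
\begin{enumerate}
\item $e\in E_0$ vanishes along a formal curve;
\item there are $e_1,e_2\in E$ such that $e\wedge e_1$ and $e\wedge e_2$ are linearly independent elements of $H^0(S,K_S+C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that $\psi=\psi_e$ satisfies $\|\psi\|\le p^{cb}$ at almost all resonant primes.

(1) Suppose that $\sup|\psi|>\|e'\|\,p^{2gb}$ on a disc $|s|\le\eta'<\eta$. By Lemma~\ref{L:theta}, the zeros of $e$ in $\{|s_i|\le\eta'\}$ lie over finitely many disjoint open discs of radius $\eta'$. Those over $|s|<\eta'$ thus form a closed analytic subset of $S^{an}$, which is algebraic. It contains a curve $\Gamma\ne C$ meeting $C$. But the reduction of $\Gamma$ is supported on $C$, so $\Gamma\cdot C=0$. This is a contradiction.

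(2) We compute in $K_\fp[[z,w]]$, with the multiplicative norm for which $|z|=1$ and $|w|^m=\eta$. Let $u,u_1,u_2$ be the coefficients of $\theta\wedge e'$, $\theta\wedge e_1'$, $\theta\wedge e_2'$. The forms $e\wedge e_i$ are integral, so $h_i=\psi u_i-\psi_{e_i}u$ has norm at most $p^{cb}$. Write $\theta=\alpha\,dz+\alpha'dw/w$. Let $\Wr$ be the Wronskian for the derivation $\alpha'\partial_z-\alpha w\partial_w$, which kills $s_i$.

If $\Res e\ne0$, we may assume $e_1,e_2\in E_0$, and we use $\Wr(\psi u_1-h_1,\psi u_2-h_2)=0$. If $\Res e=0$, we may assume $e_1\in E_0$, and we use $\Wr(u,\psi u_1-h_1)=0$. In both cases $\psi$ is a root of a polynomial with coefficients of norm at most $p^{cb}$. On $C$, the leading coefficient is $m^3$ times the Wronskian of two fixed independent holomorphic forms. Its norm is therefore at least $p^{-3b}$, and the bound follows.
\end{proof}

\section{Closed forms on $p$-adic tubes}\label{S:tubes}

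We keep the resonant prime $\fp$. Let $F/\kappa(t)$ be the generic fiber of $f$ modulo $p$. It is regular, but may fail to be smooth if $p\mid m$. Let $J$ be the largest abelian subvariety of $\Pic^0(F)$, and $B\subset J$ the largest one with good reduction at $\infty$. Our main goal is the following statement.

\begin{prop}\label{P:B}
Assume $\dim A\ge2$ and $E_0\cap H_A\ne0$. Then $H_A$ is orthogonal to $H^1_{dR}(S)$ for the cup product, and $\dim B\ge q+2$.
\end{prop}

\subsection{Analytic continuation}
Adjoin $\varpi=\sqrt\eps$ to $K_\fp$. In the analytic total space of $\cO(mC)$, with fiber variable $y$, consider the disc bundles
\[
\cT=\{|y-f_i|\le|\varpi|\}\ \subset\ \cT^+=\{|y-f_i|<|\eps|^{1/3}\}.
\]
The quotient $t$ of $y$ by the canonical section maps them to $\PP^1$. For $t\ne\infty$, the fiber $T_t$ of $\cT$ is a domain in $S^{an}$ which is locally independent of $t$.

Let $V\subset\PP^1$ be a connected affinoid on which $|\sigma|\ge|\eps|^{1/8}$. Let $M$ be a vector bundle with connection on $V\setminus\infty$, with a horizontal map to the relative $H^1_{dR}$ of $\cT$. Denote by $W(M)_t\subset M_t$ the space of classes whose image in $H^1(T_t,\cO)$ lies in the closure of zero.

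\begin{lemma}\label{L:cont}
The spaces $W(M)_t$ form a subbundle stable under the connection. Every function on $\cT|_V$ is a function of $t$.
\end{lemma}

\begin{proof}
We work locally on $V$, with a cover of $S$ by the complements of two horizontal divisors. Let $\cO^\circ$ be the ring of functions of norm at most $1$ on $V$. Put $u_i=(y-f_i)/\varpi$, in a frame of $\cO(1)$.

Modulo $\varpi$, the integral \v Cech complex of $\cT|_V$ is that of $f$ with a variable $u$ adjoined. Its terms and its cohomology are projective. Lifting a splitting, we get $\check C^0=\cO^\circ\langle u\rangle\oplus\check C'$ with $\delta|_{\check C'}$ split injective. The operator
\[
\delta'(h)=\varpi^{-1}\int_{u_0}^{u_1}h\,du,\qquad h\in\cO^\circ\langle u\rangle,
\]
is integral, and modulo $\varpi$ it is multiplication by $-\sigma$. We have $|\sigma|\ge|\eps|^{1/8}>|\varpi|$. So, as in Proposition~\ref{P:poles}, $\delta'\oplus\delta|_{\check C'}$ is locally split injective after inverting $p$. This proves the second assertion.

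Polynomials in $u$ have primitives. Hence the image of this split injection is the closure of $\delta\check C^0$, both over $V$ and in every fiber. Thus $W(M)_t$ is the kernel at $t$ of a map from $M$ to a projective Banach module. The rank of this map is generic outside a discrete set. It is also locally constant, since $T_t$ is locally constant and the map to de Rham cohomology is horizontal. So the rank is constant. The same local description shows that the kernel is stable under the connection.
\end{proof}

\subsection{The isocrystal}
The curve $F$ is geometrically unibranch. So $J$ is geometrically isogenous to the Jacobian of its normalization, and there is a morphism $F\to J^\vee$ inducing an isomorphism on rigid $H^1$. Spread it out over a small open set $U\subset\mathbb A^1_\kappa$.

Let $H$ be the overconvergent $F$-isocrystal $H^1(J^\vee/U)$, with the alternating pairing given by cup product on $F$. The space $\cT^+$ maps into the tube of the graph of $f$ in $S\times\PP^1$. By the definition and functoriality of rigid cohomology \cite{LeStum}, $H$ maps to the relative de Rham cohomology of $\cT^+$ over a strict neighborhood of $]U[$.

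By \eqref{E:sigma} and the maximum principle, $|\sigma|\ge p^{-2b}$ on the Berkovich segment from $\infty$ to the Gauss point. After shrinking $U$, Lemma~\ref{L:cont} therefore gives an overconvergent subisocrystal $W=W(H)$. We do not claim that it is stable under Frobenius.

Below, ``the annulus'' means a thin annulus $1<|t|<1+\epsilon$. By de Jong and P\'al \cite{dJ}, \cite[Theorems 1.1 and 1.2]{Pal}, the $F$-isocrystal $H$ is semisimple and its endomorphisms come from $\End(J)\otimes\mathbb Q_p$. The underlying isocrystal is also semisimple, because its socle is stable under Frobenius. Write
\[
H=H^{\rm c}\oplus H^{\rm g}\oplus H^{\rm b}.
\]
Here $H^{\rm c}$ is the constant part, $H^{\rm g}$ is the sum of the other simple subobjects which are trivial on the annulus, and $H^{\rm b}$ is the sum of the rest. This decomposition is orthogonal and stable under Frobenius, and $W$ decomposes accordingly.

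\begin{lemma}\label{L:decomp}
We have $H^{\rm c}=H^1_{dR}(S)\otimes\cO$ and $H^{\rm c}\oplus H^{\rm g}=H^1(B^\vee/U)$.
\end{lemma}

\begin{proof}
Global horizontal sections of $H$ give classes of weight one on $f^{-1}(U)$, and these extend to $S_\kappa$. The converse inclusion comes from $\Pic^0(S)\to J$.

For the second equality consider a simple factor of $J$, and let $L$ be the center of its endomorphism algebra. The projector onto $H^{\rm c}\oplus H^{\rm g}$ is central, so it is an idempotent of $L\otimes\mathbb Q_p$. The horizontal sections on the annulus are built from the Dieudonn\'e module of the abelian part, and the lattice of the toric part, of the N\'eron fiber at $\infty$ (see \cite{dJ}, \cite[\S4]{KatoTrihan}). They form a free $L\otimes K_\fp$-module, of full rank exactly in the case of good reduction. If the idempotent is non-zero, the rank is full at one place of $L$, hence at all of them.
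\end{proof}

\subsection{The disc at infinity}
Let $H'$ be the relative $H^1_{dR}$ of $\cT^+$, with logarithmic poles over $\infty$.

\begin{lemma}\label{L:Hprime}
The sheaf $H'$ is a vector bundle on a connected affinoid neighborhood $V$, in $\{|t|\ge1\}$, of the segment from $\infty$ to the Gauss point. On the annulus, $H\to H'$ is injective and respects the pairings up to a constant. Its image contains every horizontal section of $H'$.
\end{lemma}

\begin{proof}
Over a formal open neighborhood of $\infty$, choose the two charts so that $\theta$ has no zero modulo $p$ on their overlap. By Hensel's lemma, the overlap has an automorphism congruent to the identity modulo $\eps$ which preserves $C$ and carries $s_0$ to $s_1$. Regluing gives a smooth formal surface $S'$ on which $s$ is a proper map.

Lemma~\ref{L:theta} applies to $S'$, and its exceptional discs miss the segment. By continuity we can choose $V$ so that $|\sigma|\ge|\eps|^{1/8}$ on $V$ and $|\theta|\ge|\eps|^{1/100}$ over $V$. Then $S'$ is logarithmically smooth over $V$, and $s\partial_s$ lifts locally to vector fields of norm at most $|\eps|^{-1/100}$. So the Taylor series of the Gauss--Manin connection converges on discs of relative radius $|\eps|^{1/3}$. The Gauss--Manin bundle is therefore the relative de Rham cohomology of the space $\cT^+$ attached to $S'$.

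The spaces $\cT^+$ for $S$ and $S'$ are glued from the same two pieces. The gluings differ by an automorphism over $V$ which is within $|\eps|^{2/3}$ of the identity. It is the flow of a vector field tangent to the fibers, so it is homotopic to the identity on de Rham complexes. This identifies $H'$ with the Gauss--Manin bundle of $S'$, with its connection and cup product.

The preimage in $S'$ of the generic open unit disc is the tube of $F$. So the solutions of $H'$ on this disc form $H^1_{rig}(F)$, and they are exactly the solutions of $H$. Thus $H\to H'$ is injective and respects the pairings, and $H'/H$ has no solution on the generic disc. All the radii of convergence of $H'/H$ at the Gauss point are then less than $1$. By continuity of the radii \cite[Chapter 11]{Kedlaya}, $H'/H$ has no horizontal section on the annulus.
\end{proof}

The space $H^1$ is the de Rham cohomology of the tube of $C_\kappa$. Its elements therefore define horizontal sections of $H'$ over $V\cap\{|t|>1\}$.

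\begin{lemma}\label{L:rank2}
The bundle $W(H')$ contains $E_0$ and $v$. If $\beta\cup v\ne0$ for some $\beta\in E_0$, then the pairing has rank two on $W(H')$, and every class of $H^1$ in its radical is holomorphic.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:cont} we may work over a very small disc around $\infty$. We have $\tau(E_0)=0$ and $\tau(v)=\pm[\log(f_1/f_0)]$. By Proposition~\ref{P:poles}, these identities hold on a neighborhood of $C$. On $\cT$ the last cocycle is a coboundary, namely that of $-\log(y/f_i)$. This proves the first assertion.

The quotients $f_1/f_0$ and $y/f_i$ have canonical $m$-th roots. So the $m$-th roots of the $f_i$ define a cyclic \'etale cover $\widetilde S$ of a small neighborhood of $C$. Let $\widetilde C$ be the curve over $C$. The pull-back of $\cT$ to $\widetilde S$ carries a function $\zeta$ with $\zeta^m=s$. The multivalued horizontal sections of $H'$ near $\infty$ form the space $H^1_{dR}(\widetilde S)=H^1_{dR}(\widetilde C)$.

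Let $\gamma$ be such a section which lies in $W(H')$ and is an eigenvector of the monodromy. Some $\zeta^j\tau(\gamma)$ descends to $\cT$. It lies in the image of the split injection of Lemma~\ref{L:cont}. So on a slightly smaller tube we have $\tau(\gamma)=\delta a$, where $a$ is meromorphic along $\zeta=0$.

The Euler field $y\partial_y$ kills $\tau(\gamma)$. Hence $y\partial_ya$ is a global function, and by Lemma~\ref{L:cont} it is a Laurent series in $\zeta$. Integrating, we get
\[
a=\Phi(\zeta)+\lambda\log(y/f_i)+a',
\]
with $\lambda$ constant and $a'$ a meromorphic cochain on $\widetilde S$. The cochain $a'$ has no pole, since its leading term would be a section of a power of $N$ on $\widetilde C$. Therefore $\gamma\pm\lambda v$ is holomorphic on $\widetilde C$.

So the solutions of $W(H')$ lie in the span of $v$ and the isotropic space $H^0(\widetilde C,\Omega^1)$. The remaining assertions follow.
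\end{proof}

\subsection{Proof of Proposition \ref{P:B}}
By the $p$-adic analytic subgroup theorem \cite{Matev,FP}, $\log N$ lies in no proper subspace of $\operatorname{Lie}A$ defined over $\overline{\mathbb Q}$. Hence $\beta\cup v\ne0$ for every holomorphic form $\beta$ defined over $K$ and not orthogonal to $H_A$. Fix a non-zero $\beta\in E_0\cap H_A$.

On the annulus $W=W(H')\cap H$, and this contains $E_0$ and $v$. So the pairing has rank two on $W$, and classes of $H^1$ in its radical are holomorphic. The quotient of $W$ by the radical is trivial on the annulus, being spanned by $\beta$ and $v$. Thus $W^{\rm b}$ lies in the radical, and so does one of $W^{\rm c}$ and $W^{\rm g}$.

Suppose $H_A$ is not orthogonal to $H^1_{dR}(S)$. Then a global holomorphic form pairs non-trivially with $v$, so $W^{\rm g}$ lies in the radical. Hence $v-v^{\rm c}$ is holomorphic, and $\log N$ is tangent to $\Pic^0(S)$. This contradicts Lemma~\ref{L:basic}(1). Therefore $\beta^{\rm c}=v^{\rm c}=0$ and $\beta^{\rm g}\cup v^{\rm g}\ne0$. In particular $\dim B>q$.

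Suppose $\dim B=q+1$. Then $H^{\rm g}$ comes from an elliptic curve with good reduction at $\infty$. The map from $S_\kappa$ to its smooth model extends along $C$, because the fibers contain no rational curves. So the solutions of $H^{\rm g}$ on the annulus form a plane $\Pi\subset H^1$, pulled back from an elliptic quotient of $C_\kappa$.

The classes $\beta-\beta^{\rm g}$ and $v-v^{\rm g}$ lie in $H^1$ and in the radical, so they are holomorphic. Thus $\Pi$ contains the non-zero holomorphic class $\beta^{\rm g}$, and the orthogonal projector onto $\Pi$ preserves the Hodge filtration. An endomorphism of $\Pic^0(C_\kappa)$ preserving this filtration has a multiple which lifts to $R$ \cite[Theorem 3.15]{BO}. So $\Pi$ comes from an elliptic curve in $\Pic^0(C)$, and $\log N$ is tangent to it. This contradicts $\dim A\ge2$.\qed

\subsection{Global $2$-forms}

\begin{prop}\label{P:forms}
Suppose that $F$ is smooth and $\dim B\ge q+2$. Then there are $e_1,e_2\in E\otimes\overline\kappa$ such that $e_0\wedge e_1$ and $e_0\wedge e_2$ agree modulo $I^\ell$ with independent elements of $H^0(S_{\overline\kappa},K_S+C)$.
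\end{prop}

\begin{proof}
We work over $\overline\kappa$. Since $f$ is cohomologically flat, $R^1f_*\cO$ is the Lie algebra of the N\'eron model of $J$ \cite[9.5/4]{BLR}. It has $q$ trivial summands, and the others are negative because $H^1(S,\cO(-mC))=0$. So the Hodge bundle of the N\'eron model of $B$ has degree at least $\dim B-q\ge2$.

Dual abelian varieties have Hodge bundles of equal degree \cite{Suzuki}. Hence the Hodge bundle $\mathcal V$ of the N\'eron model $\mathcal B$ of $B^\vee$ has degree at least two. The smooth surjection $J\to B^\vee$ embeds $\mathcal V$ in $f_*\omega_{S/\PP^1}$.

We describe these forms near $\infty$. The $\mu_m$-torsor $\Spec\bigoplus_{j\in\mathbb Z/m}\cO(jC)$ is flat over $\overline\kappa[[\zeta]]$, where $\zeta^m=s$. Its special fiber is generically smooth, since $N$ has order exactly $m$. So the $B^\vee$-torsor to which $F$ maps splits over $\overline\kappa((\zeta))$. By the N\'eron property, applied on the smooth locus, its descent cocycle is integral. As $\mu_m$ is linearly reductive, the cocycle is cohomologous to a homomorphism $\mu_m\to\mathcal B$. The torsor thus has the model
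\[
\mathcal Y=\big(\mathcal B\times_{\overline\kappa[[s]]}\Spec\overline\kappa[[\zeta]]\big)/\mu_m .
\]
This is finite over an abelian scheme, so the map from $S$ to $\mathcal Y$ is regular along $C$.

Modulo $s$, the model $\mathcal Y$ is a thickened boundary divisor of the semiabelian variety $(\mathcal B_\infty\times\mathbb G_m)/\mu_m$. The invariant forms of this group are closed and logarithmic, and modulo $ds/s$ they make up $\mathcal V_\infty$. So for a local section $\beta$ of $\mathcal V$, the $2$-form $\theta\wedge\beta$ is logarithmic along $C$. Modulo $I^m$ it is the product of $\theta$ and a closed logarithmic form. By (a), it lies in $e_0\wedge E$ modulo $I^\ell$.

Consequently $\beta\mapsto df\wedge\beta$ embeds $\mathcal V$ in $f_*\cO(K_S+C)\otimes\cO(1)$. For large $m$ we have $H^0(S,K_S+C-mC)=0$, so the summands of $\mathcal V$ have degree at most one. At least two of them have degree one, and they give the required forms.
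\end{proof}

\section{The classification}\label{S:proof}

\subsection{Number fields}

\begin{prop}\label{P:nf}
If $(S,C)$ is defined over a number field, satisfies \eqref{star} and is not logarithmic, then $\dim A=1$ and $E_0\cap H_A\ne0$.
\end{prop}

\begin{proof}
The form $\omega$ is not holomorphic. By Lemma~\ref{L:control}, there are infinitely many resonant primes. If $E_0\cap H_A=0$, then $e_0=m\omega$ at each of them. Proposition~\ref{P:poles} then shows that $\omega$ is controlled, which is again impossible.

Suppose $\dim A\ge2$. By Proposition~\ref{P:B}, no non-zero element of $E_A$ is a global holomorphic form. We reach a contradiction using the fact that a scheme of finite type with points in infinitely many characteristics has a $\overline{\mathbb Q}$-point.

If $F$ is not smooth, then $\theta$ vanishes modulo $p$ along a horizontal curve, and $p\mid m$. If this happens at infinitely many resonant primes, (c) gives a non-zero $e\in E_A\cap E_0$ vanishing along a formal curve. Otherwise Proposition~\ref{P:forms} applies at infinitely many primes. Then (b) gives $e\in E_A$ and $e_1,e_2\in E$ such that the $e\wedge e_i$ are independent global forms. In both cases Lemma~\ref{L:criteria} makes $e$ a global holomorphic form.
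\end{proof}

\subsection{Construction of the nine-point blow-up}

\begin{prop}\label{P:halphen}
Let $(S,C)$ be a complex pair which satisfies \eqref{star} and is not logarithmic. If $\dim A=1$ and $E_0\cap H_A\ne0$, then (3) of Theorem~\ref{A} holds.
\end{prop}

\begin{proof}
Let $\varphi:C\to A^\vee$ be dual to the inclusion of $A$. Let $n$ be the order of $N$ modulo $A$, and write $N^n=\varphi^*L$. Integrating a non-zero $\beta\in E_0\cap H_A$ extends $\varphi$ to $\hS$. By \eqref{star}, $\cO_{\hS}(nC)\simeq\varphi^*L$. We obtain a finite flat map $\Psi:\hS\to\widehat L$ to the completion of $L$ along its zero section. Let $\Tr$ be its trace, viewed as an operator on functions on $\hS$.

\emph{Step 1: the trace preserves integrality.}
Spread the data out over a smooth $\mathbb Z$-algebra in which $\deg\Psi$ is invertible. Let $R$ be its localization at a prime of height one, with fraction field $K'$. On affine open sets of $A^\vee$, take an \'etale coordinate $z$ and a fiber coordinate $y$ of $L$. It suffices to correct them by higher order terms in $\cO_{\widehat L}$ so that they become integral on $\hS$. Then $\cO_{\hS_R}$ is locally free over the model of $\widehat L$ which they define.

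Suppose that $z$ and $y/w^n$ are integral modulo $I^j$. Their terms of order $j$ give local sections of $\varphi_*N^{-j}\otimes\Theta\otimes K'/R$. Here $\Theta\simeq\cO^2$ is the logarithmic tangent bundle of $L$ along the zero section. Two coordinate systems are related by a formal change of coordinates of $\widehat L$, which is integral in orders below $j$. So these sections glue modulo $L^{-j/n}\otimes\Theta\otimes K'/R$, where $L^{-j/n}=0$ if $n\nmid j$.

The bundle $\varphi_*N^{-j}/L^{-j/n}$ has no sections on the special fiber. For $n\nmid j$ this holds because $N^j\notin A$. For $n\mid j$ it holds because $\cO$ is a summand of $\varphi_*\cO$ and $\varphi^*$ is injective. So the non-integral terms come from $\widehat L$ and can be removed.

\emph{Step 2: traces of rational functions are rational.}
Let $u$ be a rational function without pole along $C$, and choose $P$ general. Let $T$ be the generic fiber of the spread, and choose $o\in T$ with $N_o$ not torsion. The function $\Tr u$ is a quotient of sections of a norm line bundle.

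Near each point of $\varphi^{-1}\varphi(P)$, the map $\Psi$ is given, up to constants, by $(\int\beta,\exp n\int\omega)$. So $\Tr u$ is obtained from $u$ and these series by composition and inversion. It inherits the estimates of Lemma~\ref{L:fixed} at the finitely many places and boundary divisors not covered by Step 1. Hence it is moderate. By Theorem~\ref{T:alg} and Lemma~\ref{L:basic}, it is rational.

\emph{Step 3: the target surface.}
Let $\mathcal K\subset\mathbb C(S)$ be the field of rational functions which come from $\widehat L$. By Step 2 it has index $\deg\Psi$, and it is dense in the completed function field of $\widehat L$. So $C$ is the only divisor above the valuation it induces on $\mathcal K$.

Let $u_0,\dots,u_r$ be projective coordinates on $S$. The coefficients of the norm of $\sum t_iu_i$ define a rational map which is regular and quasi-finite near $C$. Let $X$ be the normalization of its image in $\mathcal K$, and $Z$ the image of $C$. By Zariski's main theorem, a neighborhood of $C$ is finite over a neighborhood of $Z$, and $C$ is the preimage of $Z$. Taking traces identifies the completion of $X$ along $Z$ with $\widehat L$. We resolve the singularities of $X$, which lie away from $Z$.

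Now $Z$ is an elliptic curve with non-torsion normal bundle $L$, and $K_X|_Z=L^{-1}$. An effective pluricanonical divisor would make $L$ torsion, so $X$ is ruled. If $X$ were irregular, $A$ would come from $\Pic^0(S)$. So $X$ is rational, and $K_X+Z$ is equivalent to an effective divisor $D$ disjoint from $Z$. The components of $D$ have negative definite intersection matrix, again because $L$ is not torsion. If $D\ne0$, one of them is a $(-1)$-curve, which we contract.

We end with $-K_X\sim Z$ nef and $K_X^2=0$. Such a rational surface is the blow-up of $\PP^2$ at nine points of the image of $Z$, which is a smooth cubic.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
In cases (1) and (2), a power of $\cO_S(C)$ is unitary flat near $C$. In case (3), either the normal bundle $L$ of $Z$ is torsion and $Z$ supports a fiber of a Halphen pencil, or all the obstruction groups $H^1(Z,L^{-k})$ vanish. Infinite type follows in each case from its description by logarithmic forms \cite[Lemma 2.1]{PT}.

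Conversely, let $C$ have infinite type. If $N$ is torsion, then (1) holds by \cite[Theorem 3]{Ueda}. Otherwise \eqref{star} holds. Suppose that neither (2) nor (3) does. By Proposition~\ref{P:halphen}, $\dim A\ge2$ or $E_0\cap H_A=0$.

Spread $(S,C)$ out over a variety $T$ defined over a number field. By Hilbert irreducibility and the specialization theorems \cite[\S5]{Andre}, \cite[Chapter 11]{Serre}, there is a Zariski dense set of closed points $o$ with the following properties. Specialization preserves $E$, the N\'eron--Severi group and $\End\Pic^0(C)$. It is also injective on any prescribed finitely generated subgroup of $\Pic^0(C)$. We may thus assume that it preserves $A$, and also the lattice $\Lambda$ of numerical classes whose restriction to $C$ has a multiple in the image of $\Pic^0(S)$.

By Proposition~\ref{P:nf}, each $(S_o,C_o)$ is logarithmic. By Lemma~\ref{L:basic}(1), $\Lambda\subset C^\perp$ contains no non-zero multiple of $C$. So $\Lambda$ is negative definite, and $C_o$ must split in a double cover.

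Each component $\Gamma$ of the branch curve has its class in $\Lambda$ and satisfies $\Gamma^2+K_S\cdot\Gamma\ge-2$. Only finitely many classes do so, and each contains at most one irreducible curve. The double covers therefore form a bounded family. Since they exist over a dense set of points, one exists over the geometric generic point. So $(S,C)$ is logarithmic, a contradiction.\qed

\subsection{Proof of Theorem \ref{B}}
If $C$ has finite type, then $S\setminus C$ is holomorphically convex \cite[Corollary 2.7]{PT}. So it is Stein exactly when it contains no complete curve. If $C$ has infinite type, then $\cO_S(C)$ is unitary flat near $C$ \cite[Corollary 1.2]{KT}. Then $S\setminus C$ contains compact Levi-flat hypersurfaces and is not Stein. Finally, semipositivity is equivalent to unitary flatness near $C$ \cite[Proposition 2.1]{CFSTZ}, hence to infinite type. It remains to apply Theorem~\ref{A}.\qed

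\subsection{Singular curves}
Smoothness of $C$ matters. For an anticanonical cycle of rational curves, semipositivity depends on whether the class of $N$ in $\mathbb C^*$ has modulus one \cite{CFSTZ}. That condition is not invariant under field automorphisms.

\begin{question}
Does Theorem~\ref{A} hold for singular divisors of infinite type, if $Z$ is also allowed to be such a cycle?
\end{question}

\end{document}
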